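\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}

\title{Testing conditions for multilinear Radon-like transforms off the scaling line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper characterizes, up to endpoints, the local $L^p$-boundedness of multilinear Radon-like transforms with exponents below $2$. The underlying maps are arbitrary smooth submersions of any dimension and corank, and no scaling relation among the exponents is assumed. The testing condition compares the volume of a curved box with the Jacobians of its projections. For linear Radon-like transforms it determines the $L^p\to L^q$ range when $p<2<q$, which extends that part of the theorem of Tao and Wright from curves to submanifolds of every dimension. The proof combines optimal transport with a polynomial partition of phase space. An application gives sharp exponents on Carnot groups of arbitrary step.
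\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Let $U\subset\R^n$ be open and let $\pi_j:U\to\R^{n_j}$, $j=1,\ldots,m$, be smooth submersions. The subject of this paper is the inequality
\begin{equation}\label{form}
\int_K\prod_{j=1}^m f_j(\pi_j(x))\,dx\le C\prod_{j=1}^m\|f_j\|_{L^{p_j}(\R^{n_j})}
\end{equation}
for compact $K\subset U$ and nonnegative $f_j$. Linear maps give the Brascamp-Lieb inequalities \cite{bcct}, and the case $m=2$ is the $L^p$-improving problem for Radon-like transforms.

Two general theories are available. When the fibers of the $\pi_j$ are curves, Tao and Wright \cite{tw} and Stovall \cite{stovall} found the admissible exponents up to endpoints; see \cite{cdss} for endpoint results. For fibers of any dimension, Gressman \cite[Theorem 1]{testing} gave a necessary and sufficient testing condition for bounds on $\int_{\R^n}\prod_j|T_jf_j|^{q_j}$, where $T_j$ is a Radon-like transform of codimension $k_j$. That theorem requires polynomial incidence relations and exponents on the scaling line $n=\sum_j k_jq_j/p_j$. Later work made the condition explicit for nondegenerate operators and treated their smooth counterparts up to endpoints \cite{curvature,sublevel,rose}. The nonlinear Brascamp-Lieb inequalities of \cite{bbbcf,duncan} also lie on a scaling line. Off the line, \cite[Theorem 4]{testing} gives a sufficient condition which is not expected to be sharp. Sharp results there have concerned special families, such as those of Huang \cite{huang}, who describes the problem for arbitrary corank as open.

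The test objects needed off the line are curved boxes. A map $\varphi:\R^n\to\R^n$ will be called \emph{triangular} when
\[ \varphi^i(t)=\rho_it^i+g_i(t^1,\ldots,t^{i-1}),\qquad i=1,\ldots,n, \]
for constants $\rho_i>0$ and smooth functions $g_i$. Such a map is a bijection with constant Jacobian $J(\varphi):=\rho_1\cdots\rho_n$. For any smooth map $\Psi$, let $\|d\Psi\|:=(\det D\Psi\,D\Psi^T)^{1/2}$.

\begin{theorem}\label{main}
Let $\pi_j:U\to\R^{n_j}$ be smooth submersions and let $p_j\in[1,\infty)$, with $p_j<2$ whenever $n_j>1$. The following are equivalent.
\begin{itemize}
\item[(A)] For all exponents $\tilde p_j>p_j$ and every compact $K\subset U$, the inequality \eqref{form} holds with $\tilde p_j$ in place of $p_j$.
\item[(B)] For all exponents $\tilde p_j>p_j$, every compact $K\subset U$, and every $d$, there is a constant $C$ such that
\begin{equation}\label{test}
J(\varphi)\le C\prod_{j=1}^m\ \sup_{[0,1]^n}\|d(\pi_j\circ\varphi)\|^{1/\tilde p_j}
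\end{equation}
for all triangular polynomial maps $\varphi$ of degree at most $d$ such that $\varphi([0,1]^n)\subset K$.
\end{itemize}
The implication from (A) to (B) holds for all $p_j\in[1,\infty)$.
\end{theorem}

If $\omega$ is the tuple of columns of $D\varphi$, then $\|d(\pi_j\circ\varphi)\|$ is the quantity $\|d\pi_j\|_\omega$ of \cite{testing}. Thus \eqref{test} replaces the single frame of that paper by the field of frames along a box.

To put the result in the setting of \cite{testing}, let $\Sigma_j\subset\R^{n_0}\times\R^{n_j}$ be smooth submanifolds whose projections to both factors are submersions. Let $T_jf(x)$ be the integral of $f(y)w_j(x,y)$ over the slice $\{y:(x,y)\in\Sigma_j\}$ against a smooth positive density, where the weight $w_j$ is continuous with compact support in $\Sigma_j$. In the next statement, (B) is understood in local coordinates.

\begin{corollary}\label{radon}
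(i) Let $1\le p<2<q\le\infty$. Then $T_1:L^{\tilde p}\to L^{\tilde q}$ for all $\tilde p>p$, $\tilde q<q$, and all weights if and only if the two projections of $\Sigma_1$ satisfy (B) with exponents $(q',p)$.

(ii) Let $p_j\in[1,2)$ and let $q_j$ be positive integers. The inequality
\[ \int\prod_j|T_jf_j|^{q_j}\,dx\le C\prod_j\|f_j\|_{\tilde p_j}^{q_j} \]
holds for all $\tilde p_j>p_j$ and all weights if and only if (B) holds, with exponents $p_j$, for the maps $y_{j,i}$ on the manifold $\{(x,(y_{j,i})):(x,y_{j,i})\in\Sigma_j,\ 1\le i\le q_j\}$.
\end{corollary}
Part (i) follows from Theorem \ref{main} by duality. Part (ii) follows by expanding the powers and dominating $q_j$ normalized functions by their maximum.

Theorem \ref{main} removes both the scaling condition and the algebraic hypothesis, but it does not contain \cite[Theorem 1]{testing}, which also reaches endpoints, general weights, and all $p_j$ and $q_j$. Tests on sets cannot decide endpoints, since a restricted estimate may hold where the strong one fails \cite[Theorem 2]{testing}. The more serious limitation is the condition $p_j<2$. It is natural to conjecture that (A) and (B) are always equivalent, and this is not proved here. The restriction is used only at the inequality \eqref{final} below.

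In homogeneous situations the testing condition becomes a question about finitely many vectors. Let $G$ be a Carnot group of dimension $n$ with Lie algebra $\g=\g_1\oplus\cdots\oplus\g_s$. Let $\h_1,\ldots,\h_m$ be nonzero proper abelian subalgebras which lie in $\g_1$ and span it, and let $\pi_j:G\to G/\exp\h_j$ be the quotient maps. Given bases $\omega^j$ of the $\h_j$, let $|\omega^j|$ be the volume of the parallelepiped spanned by $\omega^j$. Let $V(\omega)$ be the largest absolute value of the determinant of $n$ iterated brackets of the basis vectors, the vectors themselves counting as brackets of length one.

\begin{theorem}\label{carnot}
For these maps, with $m\ge2$ and $p_j\in[1,2)$, statement (A) holds if and only if, for all $\tilde p_j\in(p_j,2)$,
\begin{equation}\label{frames}
\prod_{j=1}^m|\omega^j|^{1/\tilde p_j}\le C\,V(\omega)^{\sum_j1/\tilde p_j-1}
\end{equation}
uniformly over bases whose vectors have length at most one.
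\end{theorem}
Corollary \ref{free} uses this to find the full range of exponents, up to the boundary, for a family of operators whose critical point lies off the scaling line.

Several ingredients of the proof come from earlier work. Optimal transport was applied to Brascamp-Lieb inequalities by Barthe \cite{barthe}, and its use here is also close to that of Serre \cite{serre}. Polynomial partitioning is due to Guth and Katz \cite{gk}. The choice of a smallest box in Proposition \ref{hull} plays the role of the two-ends reduction in \cite{tw}. Proposition \ref{smooth} is a weak form of Yomdin-Gromov parametrization \cite{gromov}, and approximation of smooth maps by Jackson's theorem appears in this context in \cite{curvature}. The new step is Lemma \ref{key}, which uses the isotropy of conormal directions to localize a near-extremal set.

\subsection{Notation}

Superscripts denote coordinates, $|E|$ is Lebesgue measure, and $Z(P)$ is the real zero set of $P$. The proofs are by contradiction and deal with sequences. Apart from dimensions, exponents, and quantities called fixed, every object may depend on a suppressed index $\nu$. A positive sequence $\delta\to0$ and a nonprincipal ultrafilter on the indices are given. An assertion holds when the set of indices for which it is true belongs to the ultrafilter.

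Write $a\lesssim b$ if $a\le Cb$ for a fixed $C$. Write $a\lessapprox b$ if $a\le\delta^{-\epsilon}b$ for every fixed $\epsilon>0$, and $a\approx b$ if also $b\lessapprox a$. A quantity is \emph{small} if its magnitude is at most $\delta^\eta$ for some fixed $\eta>0$; otherwise its magnitude is $\gtrapprox1$. Let $\ord a$ be the limit of $\log a/\log\delta$ along the ultrafilter. If each of a sequence of increasingly strong conditions can be met, then all can be met at once: at index $\nu$, use a witness for the largest $k\le\nu$ for which one exists. This will be called \emph{diagonalization}.

Unless stated otherwise, balls have radius $\approx1$ and center of size $\lessapprox1$. A smooth map on a ball, or on the whole space, is \emph{tame} if its value at the center, or the origin, and the supremum of each derivative of positive order are $\lessapprox1$. A map tame on $2B$ agrees on $B$ with one tame on the whole space, and such extensions will be made silently. Compositions of tame maps are tame. So are products, local inverses of maps with Jacobian $\approx1$, and short-time flows, on suitably small balls. By Jackson's theorem \cite{bbl} and diagonalization, a tame map can be approximated on any ball by a polynomial map of degree $\lessapprox1$, with $C^k$ error at most $\delta^k$ for every fixed $k$.

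A \emph{random point} is a random vector of size $\lessapprox1$. Bounds on random quantities are always uniform over the sample space. To \emph{refine} is to condition on an event of probability $\gtrapprox1$. By pigeonholing, one may refine so that
\begin{itemize}
\item a quantity between two fixed powers of $\delta$ is $\approx$ a constant;
\item a quantity of size $\lessapprox1$ is either small or of size $\approx1$;
\item a random point lies in a ball of any prescribed radius $\approx1$.
\end{itemize}
The last operation, with the radius chosen small in terms of the maps at hand, is called \emph{localizing}.

A random point $x$ is \emph{generic} if, for every nonzero polynomial $P$ of degree $\lessapprox1$ and every small $\rho$, the probability that $x$ is within $\rho$ of $Z(P)$ is small. Genericity survives refinement, small perturbations, and deletion of coordinates.

\subsection{About the organization of this paper}

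Section \ref{genericsec} develops a calculus for generic points and proves Lemma \ref{key}. Section \ref{suffsec} combines the lemma with optimal transport and deduces that (B) implies (A). Section \ref{appsec} proves Theorem \ref{carnot}, and Section \ref{necsec} proves that (A) implies (B). Two technical propositions are proved in Section \ref{appendix}.

\section{Generic points and phase space}\label{genericsec}
\subsection{Initial facts regarding generic points}

A semialgebraic set has complexity at most $D$ if it is defined by sign conditions on at most $D$ polynomials of degree at most $D$. The complexity of a function is that of its graph. The following fact is proved in Section \ref{appendix}.

\begin{proposition}\label{smooth}
Let $x$ be generic, and let $f$ be either tame or semialgebraic of complexity $\lessapprox1$. Suppose $|f(x)|\le\rho$, where $\rho$ is a constant with $\ord\rho<\infty$. After refinement, $x$ lies in a ball $B$ such that $f/\rho$ is tame on $2B$.
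\end{proposition}
In particular, an identity between tame functions which holds up to a small error at a generic point may be differentiated, after refinement.

\begin{proposition}\label{coords}
Let $y$ be a random point. After refinement, one can select some of its coordinates so that together they are generic, and every other coordinate differs by a small amount from a tame function of the selected coordinates preceding it. Any generic initial segment of $y$ is among the selected coordinates.
\end{proposition}
\begin{proof}
Examine the coordinates in order. Let $y'$ consist of those already selected and let $t$ be the next one. If $(y',t)$ is generic, select $t$. Otherwise, after refinement, $(y',t)$ is at small distance from a random point $(z,s)\in Z(P)$, where $P\neq0$ has degree $\lessapprox1$. The point $z$ is generic, so after another refinement $P(z,\cdot)$ is not identically zero. Refine so that $s$ is the $i$-th real root $f(z)$ of $P(z,\cdot)$ for a single $i\le\deg P$. Extended by zero, $f$ is semialgebraic of complexity $\lessapprox1$. By Proposition \ref{smooth} it is tame near $z$ after refinement, and then $t-f(y')$ is small.
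\end{proof}

If $y$ is not generic, one may first refine so that it stays at small distance from some $Z(P)$. Proposition \ref{coords} then shows that, after refinement, some $y^i-g(y^1,\ldots,y^{i-1})$ is small, with $g$ tame. By Fubini's Theorem, a uniformly distributed point of the unit cube is therefore generic.

\begin{proposition}\label{submersion}
If $x$ is generic, $\Psi$ is tame, and $\|d\Psi(x)\|\approx1$, then $\Psi(x)$ is generic.
\end{proposition}
\begin{proof}
Otherwise some $\Psi^i-g(\Psi^1,\ldots,\Psi^{i-1})$ is small at $x$ after refinement. Differentiating shows that $\|d\Psi(x)\|$ is small.
\end{proof}

The next two propositions provide coordinates adapted to an arbitrary set and to its projections.

\begin{proposition}\label{hull}
Let $E\subset\R^n$ be a Borel subset of a ball with $\ord|E|<\infty$. There are a tame triangular map $\varphi$ and a Borel subset $F$ of a ball such that
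\begin{equation}\label{pair}
\varphi(F)\subset E,\qquad J(\varphi)|F|\approx|E|,
\end{equation}
and a uniformly distributed point of $F$ is generic.
\end{proposition}
\begin{proof}
Consider all pairs $(\varphi,F)$ satisfying \eqref{pair}; the identity map gives one. Each has $\ord J(\varphi)\le\ord|E|$, and by diagonalization some pair maximizes $\ord J(\varphi)$. Suppose a uniform point of $F$ is not generic. Then there is $F'\subset F$ with $|F'|\approx|F|$ on which $|x^i-g(x^1,\ldots,x^{i-1})|\le\delta^\eta$, for some $i$, tame $g$, and fixed $\eta>0$. Let $\psi$ replace the coordinate $t^i$ by $\delta^\eta t^i+g(t^1,\ldots,t^{i-1})$. The pair $(\varphi\circ\psi,\psi^{-1}(F'))$ satisfies \eqref{pair} and contradicts maximality.
\end{proof}

\begin{proposition}\label{target}
Let $x$ be generic and let $\Psi$ be a tame map into $\R^k$ with $\|d\Psi(x)\|\ge\delta^N$ for some fixed $N$. After refinement, $x$ lies in a ball $B$ such that $\Psi=\psi\circ\tilde\Psi$ on $2B$, where $\psi$ is tame and triangular, $\tilde\Psi$ is tame, and $\|d\tilde\Psi\|\approx1$. In particular, $\|d\Psi\|\approx J(\psi)$ on $2B$.
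\end{proposition}
\begin{proof}
By induction, suppose $\tilde\Psi^1,\ldots,\tilde\Psi^{k-1}$ have been found. After localizing, these functions $y$ and some of the original coordinates $v$ form a tame coordinate system with tame inverse. The random point remains generic in these coordinates, by Proposition \ref{submersion}. There $|\partial_v\Psi^k|\gtrapprox\delta^N$, so one may refine to make $|\partial_v\Psi^k|\approx\rho$ for a constant $\rho$. By Proposition \ref{smooth}, $\rho^{-1}\partial_v\Psi^k$ is tame on a ball, with center $(y_0,v_0)$, say. Set
\[ g_k(y):=\Psi^k(y,v_0),\qquad \tilde\Psi^k:=\rho^{-1}(\Psi^k-g_k(y)). \]
Integration in $v$ shows that $\tilde\Psi^k$ is tame. Also $|\partial_v\tilde\Psi^k|\approx1$ at the random point, and hence on a ball after localizing.
\end{proof}

\subsection{Symplectic considerations and Lemma \ref{key}}

Fix $c_1,\ldots,c_m\in(0,1]$ with $c_j\ge1/2$ whenever $n_j>1$. An \emph{extremal configuration} consists of tame maps $\pi_j$ into $\R^{n_j}$ and Borel sets $E$ and $E_j\supset\pi_j(E)$ of positive measure, each contained in a ball, with the following properties: a uniform point of $E$ is generic, $\|d\pi_j\|\approx1$ on $E$, and
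\begin{equation}\label{extremal}
\frac{|E'|}{|E|}\lessapprox\prod_{j=1}^m\left(\frac{|E_j'|}{|E_j|}\right)^{c_j}
\end{equation}
for all Borel sets $E'\subset E$ and $E_j'\supset\pi_j(E')$. These properties persist when $E$ is replaced by a subset of measure $\approx|E|$.

The main lemma says that such a configuration admits few linear relations among covectors pulled back from the targets. The covectors may depend on the base point in a completely irregular way.

\begin{lemma}\label{key}
In an extremal configuration, let $I_j(y)\subset\R^{n_j}$ be a subspace of dimension $a_j$ depending in a Borel way on $y\in E_j$. For $x\in E$, define
\begin{equation}\label{Lx}
L_x:\bigoplus_jI_j(\pi_j(x))\to\R^n,\qquad L_x\theta:=\sum_jD\pi_j(x)^T\theta_j.
\end{equation}
If $L_x$ has small norm on a subspace of dimension $z$, uniformly for $x\in E$, then
\[ z\le\sum_j(1-c_j)a_j. \]
\end{lemma}

Three tools are needed. The first is an approximate reduction of closed forms, proved in Section \ref{appendix}.

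\begin{proposition}\label{darboux}
Let $w$ be generic and let $\omega$ be a tame closed $2$-form. After refinement, there are a ball $B$ containing $w$, an integer $s\geq 0$, a tame map $\alpha$ into $\R^{2s}$, and a tame $2$-form $\bar\omega$ on $\R^{2s}$ such that, on $2B$, one has $\|d\alpha\|\approx1$, $\det\bar\omega\circ\alpha\approx1$, and $\omega-\alpha^*\bar\omega$ is small.
\end{proposition}

The second is the bound on the dimension of an isotropic subspace. Let $\bar\omega$ be an alternating form on $\R^{2s}$ with $\|\bar\omega\|\lessapprox1$ and $\det\bar\omega\approx1$, and let $M:\R^g\to\R^{2s}$ be linear. Then
\begin{equation}\label{isotropic}
|Mv|\gtrapprox|v|\text{ for all }v\text{ and }M^*\bar\omega\text{ small}\quad\Longrightarrow\quad g\le s.
\end{equation}
Indeed, if the range $T$ of $M$ has dimension greater than $s$, it contains a unit vector $v$ such that $\bar\omega(v,\cdot)$ vanishes on the Euclidean complement of $T$. Since $\bar\omega(v,\cdot)$ is small on $T$, this contradicts $\det\bar\omega\approx1$.

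The third is polynomial partitioning. Call the components of $\R^k\setminus Z(P)$ the \emph{cells} of $P$. A polynomial of degree $D$ on $\R^k$ has at most $C_k(D+1)^k$ cells \cite{warren}. Given an absolutely continuous probability measure on $\R^k$ and $D\geq 1$, there is a nonzero polynomial of degree at most $D$ whose cells each have measure at most $C_kD^{-k}$ \cite{gk}, \cite[Theorem 1.4]{guth}.

\begin{proof}[Proof of Lemma \ref{key}]
Assume $z\ge1$, and use singular vectors to make a Borel choice of the $z$-dimensional subspace. Choose $x$ uniformly in $E$, and then choose $\theta$ uniformly in the unit ball of that subspace. Set $y_j:=\pi_j(x)$, which is generic by Proposition \ref{submersion}.

\emph{Step 1: reduction of each phase space.} Apply Proposition \ref{coords} to $(y_j,\theta_j)$. This gives a generic point $w_j=(y_j,\xi_j)$, where $\xi_j$ consists of $g_j$ coordinates of $\theta_j$, and a tame map $\Theta_j$ such that $\theta_j-\Theta_j(w_j)$ is small. The selected coordinates of $\Theta_j(y,\xi)$ are $\xi$ itself. Apply Proposition \ref{darboux} to
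\[ \omega_j:=\sum_id\Theta_j^i\wedge dy^i \]
to obtain $s_j$, $\alpha_j$, and $\bar\omega_j$. By approximation, $\alpha_j$ may be taken to be a polynomial map of degree $\lessapprox1$. The point $A_j:=\alpha_j(w_j)\in\R^{2s_j}$ is generic.

The form $\omega_j$ vanishes on pairs of vectors in the $\xi$ directions, and any such vector $v$ satisfies $|\omega_j(v,\cdot)|\ge|v|$. Hence $|D\alpha_j\,v|\gtrapprox|v|$, and \eqref{isotropic} gives $g_j\le s_j$. After localizing, Taylor's Theorem also gives
\begin{equation}\label{injective}
|\alpha_j(y,\xi)-\alpha_j(y,\xi')|\gtrapprox|\xi-\xi'|
\end{equation}
on a ball containing $w_j$. Put $e_j:=\min\{a_j,s_j\}$.

\emph{Step 2: isotropy.} Let $A:=(A_1,\ldots,A_m)$ and apply Proposition \ref{coords} to $(A,x,w_1,\ldots,w_m)$. The selected coordinates form a generic point $\zeta=(A',\zeta'')$, where $A'$ consists of $k$ coordinates of $A$. Up to small errors,
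\[ A_j=\Phi_j(A'),\qquad x=X(\zeta),\qquad w_j=W_j(\zeta)=(Y_j(\zeta),\Xi_j(\zeta)) \]
for tame maps, and $\Phi=(\Phi_1,\ldots,\Phi_m)$ reproduces $A'$ among its coordinates. The tame functions
\[ Y_j-\pi_j\circ X,\qquad\sum_j(D\pi_j\circ X)^T(\Theta_j\circ W_j),\qquad\alpha_j\circ W_j-\Phi_j \]
are small at $\zeta$. By Proposition \ref{smooth} they are small with all their derivatives, after refinement. The first two show that the $1$-form $\sum_j(\Theta_j\circ W_j)\cdot dY_j$ is small with its derivatives. Its exterior derivative $\sum_jW_j^*\omega_j$ is therefore small at $\zeta$. The third then shows that $\sum_j\Phi_j^*\bar\omega_j$ is small at $A'$. Since $|D\Phi\,v|\ge|v|$, \eqref{isotropic} yields
\begin{equation}\label{half}
k\le\sum_js_j.
\end{equation}
Replace $\Phi$ by a polynomial approximation of degree $\lessapprox1$. Let $\rho$ be a small number bounding $|A-\Phi(A')|$ and every $|\theta_j-\Theta_j(w_j)|$.

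\emph{Step 3: partitioning.} By genericity there is a fixed $\kappa>0$ such that, for each $j$ and each nonzero $P$ of degree at most $\delta^{-2\kappa}$, the point $A_j$ is within $\rho$ of $Z(P)$ with probability at most $1/(4m)$. Decrease $\kappa$ so that $D:=\delta^{-\kappa}$ satisfies $D\rho\le1$.

Partition, with degree $D$, the law of $A_j$ plus an independent uniform vector of length at most $\rho$. Multiply the resulting polynomial by the linear factors of a grid of spacing $1/D$ which covers the range of $A_j$. This gives a polynomial $P_j$ of degree $\lessapprox D$. (If $s_j=0$, take $P_j=1$.) Discard the samples for which some $A_j$ is within $\rho$ of $Z(P_j)$; they have total probability at most $1/4$. Each cell of $P_j$ now receives probability $\lesssim D^{-2s_j}$, and each occupied cell has diameter $\lesssim1/D$.

Let $I_j'(y)$ be the projection of $I_j(y)$ to the coordinates $\xi$. Its dimension is at most $\min\{a_j,g_j\}\le e_j$. For each cell $O$ of $P_j$, define the Borel set
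\[ E_j^O:=\{y\in E_j:\alpha_j(y,\xi)\in O\text{ for some }\xi\in I_j'(y)\}. \]
If $A_j\in O$, then $y_j\in E_j^O$. Counting the cells of $P_j\circ\alpha_j(y,\cdot)$ on $I_j'(y)$ shows that each $y$ belongs to $\lessapprox D^{e_j}$ of these sets. Thus $\sum_O|E_j^O|\lessapprox D^{e_j}|E_j|$. By Chebyshev's inequality, after discarding cells of total probability at most $1/(4m)$ for each $j$, every remaining cell satisfies
\begin{equation}\label{light}
|E_j^O|\lessapprox D^{e_j-2s_j}|E_j|.
\end{equation}

For each surviving sample, $A_j$ and $\Phi_j(A')$ lie in the same cell. The tuple of cells containing $A_1,\ldots,A_m$ is therefore determined by the cell of $\prod_jP_j\circ\Phi_j$ which contains $A'$. So there are $\lessapprox D^k$ possible tuples. Choose a tuple $(O_1,\ldots,O_m)$ whose surviving samples form an event $\mathcal G$ of probability $\gtrapprox D^{-k}$. This bound also holds in the original, unrefined probability space.

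\emph{Step 4: testing.} Consider two samples in $\mathcal G$ with the same $x$. By \eqref{injective}, their values of $\xi_j$ differ by $\lessapprox1/D$. Their values of $\theta$ then differ by $\lessapprox1/D$ as well, since $\rho\le1/D$. In the original space, the conditional probability of $\mathcal G$ given $x$ is therefore $\lessapprox D^{-z}$. The set $E'$ on which this conditional probability is positive must satisfy
\[ |E'|\gtrapprox D^{z-k}|E|,\qquad\pi_j(E')\subset E_j^{O_j}. \]
Insert these facts and \eqref{light} into \eqref{extremal}. Because $D$ is a fixed negative power of $\delta$, it follows that $z-k\le\sum_jc_j(e_j-2s_j)$. By \eqref{half},
\begin{equation}\label{final}
z\le\sum_j\big[(1-c_j)e_j-(2c_j-1)(s_j-e_j)\big].
\end{equation}
If $c_j\ge1/2$, the $j$-th term is at most $(1-c_j)a_j$. If $n_j=1$, then $2s_j\le1+g_j\le2$, and $s_j=1$ forces $g_j=1$ and hence $a_j=1$. So $s_j=e_j$ in this case, and the same bound holds.
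\end{proof}

\section{Bounds for extremal configurations}\label{suffsec}
\subsection{Statement and proof of Theorem \ref{transport}}

Lemma \ref{key} is a statement about dimensions. Optimal transport converts it into a statement about volumes.

\begin{theorem}\label{transport}
Suppose in addition that $1,c_1,\ldots,c_m$ are linearly independent over $\mathbb Q$. For all sufficiently small fixed $\eta>0$, every extremal configuration with $\ord|E|<\infty$ satisfies
\[ |E|\lessapprox\prod_j|E_j|^{c_j+\eta}. \]
\end{theorem}
\begin{proof}
By the theorems of Brenier and McCann \cite{brenier,mccann}, there is a convex function $\phi_j$ whose gradient pushes normalized Lebesgue measure on $E_j$ to normalized Lebesgue measure on the unit ball $\mathbb B_j$ of $\R^{n_j}$. Its Alexandrov Hessian $H_j$ satisfies $\det H_j=|\mathbb B_j|/|E_j|$ almost everywhere on $E_j$. One may take $\phi_j$ to be a supremum of affine functions with slopes of length at most one.

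Let $B$ be a ball containing $E$. Since the $\pi_j$ are tame, there is $\Lambda\approx1$ such that
\[ \phi(x):=\sum_j\phi_j(\pi_j(x))+\Lambda|x|^2 \]
is convex on $2B$, has Lipschitz constant $\lessapprox1$ there, and satisfies
\[ D^2\phi\ge\Gamma:=I+\sum_jD\pi_j^T\,(H_j\circ\pi_j)\,D\pi_j \]
almost everywhere on $E$. (Submersions pull null sets back to null sets.) The integral of the Alexandrov determinant $\det D^2\phi$ over $B$ is at most the volume of the subgradient image of $B$ \cite[Chapter 4]{villani}, which is $\lessapprox1$. After discarding half of $E$, therefore,
\begin{equation}\label{detbound}
\det\Gamma\lessapprox1/|E|.
\end{equation}

Let $\lambda_{j,1}\ge\lambda_{j,2}\ge\cdots$ be the eigenvalues of $H_j(\pi_j(x))$. By \eqref{detbound} they are bounded by a fixed power of $1/\delta$. Refine $E$ so that $\max\{1,\lambda_{j,i}\}\approx\delta^{-t_{j,i}}$ for fixed numbers $t_{j,i}\ge0$. For $t>0$, let $a_j(t)$ be the number of $i$ with $t_{j,i}>t$. Then
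\begin{equation}\label{layers}
\int_0^\infty a_j(t)\,dt=\sum_it_{j,i}\ge\ord|E_j|.
\end{equation}
Let $I_j(y)$ be the span of the first $a_j(t)$ eigenvectors of $H_j(y)$, chosen in a Borel way, and form the map $L_x$ of \eqref{Lx}. Only finitely many such maps arise as $t$ varies. Refine so that each has $b(t)$ singular values $\approx1$ and its other singular values small. Lemma \ref{key}, with $z=\sum_ja_j(t)-b(t)$, gives $b(t)\ge\sum_jc_ja_j(t)$.

By linear independence over $\mathbb Q$, this inequality is strict unless all $a_j(t)$ vanish. The integers involved are bounded by the dimensions, so
\[ b(t)\ge\sum_j(c_j+\eta)a_j(t) \]
for all sufficiently small fixed $\eta$. On the other hand, $\Gamma\ge I+\delta^{-t}L_xL_x^T$. So all eigenvalues of $\Gamma$ are at least one, and at least $b(t)$ of them are $\gtrapprox\delta^{-t}$. Now \eqref{detbound} and \eqref{layers} give
\[ \ord|E|\ge\int_0^\infty b(t)\,dt\ge\sum_j(c_j+\eta)\ord|E_j|.\qedhere \]
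\end{proof}

\subsection{Proof of Theorem \ref{main}: Sufficiency of the testing condition}

Assume (B) and fix $\tilde p_j>p_j$. Choose $c_j\in(1/\tilde p_j,1/p_j)$, with $c_j>1/2$ when $n_j>1$, so that $1,c_1,\ldots,c_m$ are linearly independent over $\mathbb Q$. Choose $\eta$ as in Theorem \ref{transport} with $c_j+\eta<1/p_j$. It suffices to prove, for each closed cube $Q\subset U$, that
\begin{equation}\label{restricted}
|\{x\in Q:\pi_j(x)\in E_j\text{ for all }j\}|\le C\prod_j|E_j|^{c_j}.
\end{equation}
Indeed, the sets $\pi_j(Q)$ are bounded and $c_j>1/\tilde p_j$, so (A) follows by summing over dyadic level sets. Extend each $\pi_j$ from a neighborhood of $Q$ to a smooth compactly supported map.

The first task is to produce a near-extremal set. For $0<\tau<1$, define
\[ \Pi_j(u,x):=\pi_j(x)+\tau u_j,\qquad u=(u_1,\ldots,u_m)\in\prod_j[0,1]^{n_j},\quad x\in Q. \]
Let $R(\tau)$ be the least constant such that $|E|\le R(\tau)\prod_j|E_j|^{c_j}$ for all Borel sets $E$ of pairs $(u,x)$ and all Borel $E_j\supset\Pi_j(E)$. Integrating first in $u$ shows that $R(\tau)\le|Q|\prod_j\tau^{-n_jc_j}<\infty$. If $R(\tau)$ is bounded, then Fatou's Lemma gives \eqref{restricted} for open sets $E_j$, and outer regularity gives it in general.

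Suppose instead that $R=R(\tau)\to\infty$ along a sequence. Choose $E$ and uniformly bounded $E_j\supset\Pi_j(E)$ with
\begin{equation}\label{near}
|E|\ge\frac R2\prod_j|E_j|^{c_j}>0,
\end{equation}
and set $\delta:=\prod_j|E_j|$. Then $\delta\to0$ and $|E|\gtrsim\delta$. Apply Proposition \ref{hull} to $E$, listing the coordinates $u$ before $x$, to obtain $\varphi$ and $F$. Write $J:=J(\varphi)$, and note that $J\gtrapprox\delta$ and $|F|\gtrapprox\delta$.

The singular values of $D\varphi$ are $\lessapprox1$ and have product $J$, so each is $\gtrapprox J$. Hence $\|d(\Pi_j\circ\varphi)\|\gtrapprox J^{n_j}$ on $F$. By Proposition \ref{target}, after refining $F$, it lies in a ball $B$ such that
\[ \Pi_j\circ\varphi=\psi_j\circ\tilde\pi_j\quad\text{on }2B. \]
Put $J_j:=J(\psi_j)$. Let $F_j$ be the intersection of $\psi_j^{-1}(E_j)$ with a ball containing $\tilde\pi_j(B)$, so that $J_j|F_j|\le|E_j|$. If $F'\subset F$ and $F_j'\supset\tilde\pi_j(F')$, then the definition of $R$ and \eqref{near} give
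\[ J|F'|\le R\prod_j(J_j|F_j'|)^{c_j},\qquad J|F|\gtrapprox R\prod_j(J_j|F_j|)^{c_j}. \]
Thus $\tilde\pi_j$, $F$, and $F_j$ form an extremal configuration. By Theorem \ref{transport},
\begin{equation}\label{inside}
|F|\lessapprox\prod_j|F_j|^{c_j+\eta}.
\end{equation}

The testing condition supplies the matching bound for the Jacobians. Take a point $(t_0',t_0'')\in F$, split in the same way as $(u,x)$. Since $\varphi$ is triangular, the $u$-component of $\varphi(t_0',\cdot)$ is constant. Its $x$-component is a tame triangular map $\varphi_0$ with $J(\varphi_0)\gtrapprox J$. Within distance $\approx1$ of $t_0''$,
\[ \|d(\pi_j\circ\varphi_0)\|\le\|d(\Pi_j\circ\varphi)\|\lessapprox J_j. \]
Fix $\epsilon>0$, and let $\varphi_1$ be the Taylor polynomial of degree $d$ at the origin of $t\mapsto\varphi_0(t_0''+\delta^\epsilon t)$. It is triangular, with $J(\varphi_1)=\delta^{n\epsilon}J(\varphi_0)$, and it maps $[0,1]^n$ into a fixed compact subset of $U$. The $C^1$ error of the approximation on $[0,1]^n$ is $\lessapprox\delta^{\epsilon d}$. Since $\ord J_j<\infty$, a large fixed $d$ ensures $\|d(\pi_j\circ\varphi_1)\|\lessapprox J_j$ there. Applying \eqref{test} with exponents $1/(c_j+\eta)$ gives $\delta^{n\epsilon}J\lessapprox\prod_jJ_j^{c_j+\eta}$. As $\epsilon$ is arbitrary,
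\begin{equation}\label{outside}
J\lessapprox\prod_jJ_j^{c_j+\eta}.
\end{equation}
Multiplying \eqref{inside} by \eqref{outside} yields
\[ |E|\lessapprox\prod_j|E_j|^{c_j+\eta}=\delta^\eta\prod_j|E_j|^{c_j}, \]
which contradicts \eqref{near}. Hence (B) implies (A). \qed

\section{Applications}\label{appsec}
\subsection{Normalizing a failure of the testing condition}

The following observation is used both here and in Section \ref{necsec}. It places no restriction on the $p_j\in[1,\infty)$.

\begin{proposition}\label{failure}
Suppose (B) fails. Then, for all fixed $r_j>p_j$ sufficiently close to $p_j$, there are a scale $\delta$ and triangular polynomial maps $\varphi$ of bounded degree, sending $[0,1]^n$ into a fixed compact subset of $U$, with the following property. There is a set $F\subset[0,1]^n$ with $|F|\approx1$, contained in a ball $B$, such that $\pi_j\circ\varphi=\psi_j\circ\tilde\pi_j$ on $2B$ as in Proposition \ref{target}, and
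\begin{equation}\label{violation}
J(\varphi)^{-1}\prod_jJ(\psi_j)^{1/r_j}\quad\text{is small}.
\end{equation}
\end{proposition}
\begin{proof}
Take $\tilde p_j$, $K$, $d$, and a sequence of maps $\varphi$ along which the ratio of the two sides of \eqref{test} is unbounded and tends to infinity. The coefficients of $\varphi$ are bounded. Let $M_j\lesssim1$ be the supremum of $\|d(\pi_j\circ\varphi)\|$ on $[0,1]^n$ and set $\delta:=\prod_jM_j$. Then $\delta\to0$ and $J(\varphi)\gtrsim\delta$, so $\|d(\pi_j\circ\varphi)\|\gtrsim\delta^{n_j}$. Apply Proposition \ref{target} to a uniform point of the unit cube. Since $J(\psi_j)\lessapprox M_j$, \eqref{violation} holds whenever $r_j<\tilde p_j$ for all $j$.
\end{proof}

\subsection{Proof of Theorem \ref{carnot}}

Use exponential coordinates on $G$, in which Haar measure is Lebesgue measure. Identify $G/\exp\h_j$ with a graded complement of $\h_j$ in $\g$ by means of the measure-preserving coordinates $(y,h)\mapsto\exp y\exp h$.

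For necessity, let $\mathcal L$ be the symmetric convex hull of all iterated brackets of the basis vectors. Its volume is comparable to $V(\omega)$, and $[\mathcal L,\mathcal L]\subset\mathcal L$. By the Baker-Campbell-Hausdorff formula, the set $S:=\exp\mathcal L$ satisfies $S\cdot S\subset\exp(C\mathcal L)$. Therefore
\[ |\pi_j(S)|\,|\omega^j|\lesssim|S\cdot\exp(\mathcal L\cap\h_j)|\lesssim V(\omega). \]
Testing \eqref{form} on the characteristic functions of the sets $\pi_j(S)$ gives \eqref{frames}. This argument is valid for all exponents.

For sufficiency, suppose \eqref{frames} holds but (B) fails, and apply Proposition \ref{failure} with $r_j<2$. After localizing, $\ker D\tilde\pi_j$ has a tame orthonormal frame $\{W_{j,i}\}_i$. Let $\vartheta$ be the pullback by $\varphi$ of the left-invariant Maurer-Cartan form. Then $|\det\vartheta|=J(\varphi)$ and $\vartheta(W_{j,i})\in\h_j$. Let $\omega^j:=\{\vartheta(W_{j,i})\}_i$, evaluated at one point of $F$. These vectors have bounded length, so \eqref{frames} applies to them after scaling by a fixed constant. Computing the Jacobian of $\varphi$ in the coordinates $(y,h)$ gives
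\begin{equation}\label{coarea}
J(\varphi)\approx|\omega^j|\,\|d(\pi_j\circ\varphi)\|\approx|\omega^j|\,J(\psi_j).
\end{equation}

The Maurer-Cartan equation reads
\[ \vartheta([W,W'])=W\vartheta(W')-W'\vartheta(W)+[\vartheta(W),\vartheta(W')]. \]
By induction, $\vartheta$ sends a bracket of length $l$ of the fields $W_{j,i}$ into $\g_1\oplus\cdots\oplus\g_l$, and the component in $\g_l$ is the corresponding bracket of the vectors $\vartheta(W_{j,i})$. Every nonzero determinant in the definition of $V(\omega)$ uses exactly $\dim\g_l$ brackets of length $l$. By block triangularity, it equals the determinant of $\vartheta$ applied to $n$ tame vector fields. Hence $V(\omega)\lessapprox J(\varphi)$. Since $\sum_j1/r_j>1$, \eqref{frames} and \eqref{coarea} now give
\[ \prod_j\left(\frac{J(\varphi)}{J(\psi_j)}\right)^{1/r_j}\lessapprox J(\varphi)^{\sum_j1/r_j-1}, \]
contradicting \eqref{violation}. So (B) holds, and Theorem \ref{main} gives (A). \qed

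\subsection{A family of sharp estimates off the scaling line}

For $d\ge1$ and $s\ge2$, let $\g$ be the Lie algebra generated by two $d$-dimensional abelian subalgebras $\h_1,\h_2$, subject to no other relation than nilpotency of step $s$. Let $\mathcal Q:=\sum_l l\dim\g_l$ and $H_j:=\exp\h_j$. For a continuous, compactly supported $\chi\ge0$ on $G$ which is positive at the identity, define
\[ Tf(gH_1):=\int_{H_1}f(ghH_2)\chi(gh)\,dh. \]

\begin{corollary}\label{free}
The operator $T$ maps $L^p$ to $L^q$ when $(1/p,1/q)$ is interior to the triangle with vertices
\[ (0,0),\qquad(1,1),\qquad\left(\frac{\mathcal Q}{2\mathcal Q-2d},\frac{\mathcal Q-2d}{2\mathcal Q-2d}\right). \]
It is unbounded when $p<q$ and $(1/p,1/q)$ lies outside the closed triangle.
\end{corollary}
\begin{proof}
The group $GL(\h_1)\times GL(\h_2)$ acts on $\g$ by automorphisms. The absolute value of the determinant of the action of $(M_1,M_2)$ is a character, so it equals $|\det M_1|^{b_1}|\det M_2|^{b_2}$. Symmetry and dilation give $b_1=b_2=b:=\mathcal Q/(2d)$. Thus $V(\omega)$ is a constant multiple of $(|\omega^1||\omega^2|)^b$. With exponents $(q',p)$, the inequality \eqref{frames} becomes
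\[ \min\{1/q',1/p\}\ge b\,(1/p-1/q), \]
which describes the two lower sides of the triangle. It is necessary for all exponents, by the first part of the proof of Theorem \ref{carnot}. At the third vertex $p=q'<2$, so Theorem \ref{carnot} gives boundedness at points arbitrarily close to it. Interpolation with the trivial $L^p\to L^p$ bounds finishes the proof.
\end{proof}

For $T$ and its adjoint, the scaling lines of \cite{testing} pass through the third vertex only if $\mathcal Q=2(\dim G-d)$, that is, only if $s=2$. The case $d=1$ is covered by \cite{tw}. The first remaining case, $d=2$ and $s=3$, is an average over surfaces in $\R^{18}$ with critical exponents $p=23/12$ and $q=23/11$.

\section{Proof of Theorem \ref{main}: Necessity of the testing condition}\label{necsec}

Suppose (A) holds and (B) fails, and apply Proposition \ref{failure}. The set $\varphi(F)$ has measure $\approx J(\varphi)$. Its image under $\pi_j$ is contained in $\psi_j(B_j)$, where $B_j$ is a ball containing $\tilde\pi_j(B)$, and $|\psi_j(B_j)|\approx J(\psi_j)$. Applying \eqref{form} with exponents $r_j$ to the characteristic functions of the sets $\psi_j(B_j)$ gives
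\[ J(\varphi)\lessapprox\prod_jJ(\psi_j)^{1/r_j}. \]
This contradicts \eqref{violation}, and the proof of Theorem \ref{main} is complete. \qed

\section{Appendix}\label{appendix}

Two standard facts from real algebraic geometry are used below \cite[Chapters 11 and 14]{bpr}. When the number of variables is fixed, quantifier elimination increases complexity at most polynomially. Also, a semialgebraic function of complexity $D$ is smooth off the zero set of a nonzero polynomial of degree $D^{O(1)}$.

\begin{proof}[Proof of Proposition \ref{smooth}]
A tame function differs from a polynomial of degree $\lessapprox1$ by an error whose derivatives of each fixed order are at most $\rho$ near the range of $x$. So it suffices to treat semialgebraic $f$.

Fix $k$ and let $r:=\delta^{1/(2k^2)}$. If $S$ is semialgebraic of complexity $\lessapprox1$, its boundary lies in the zero set of a nonzero polynomial of degree $\lessapprox1$. Outside an event of small probability, the closed ball $B(x,r)$ is therefore either contained in $S$ or disjoint from it. Apply this to the sets
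\[ S_\alpha:=\{|\partial^\alpha f|\le(2/r)^{|\alpha|}\rho\},\qquad|\alpha|\le k. \]
Outside another such event, $f$ is smooth on $B(x,r)$. Since $x\in S_0$, the ball lies in $S_0$. If it lies in $S_\alpha$ with $|\alpha|<k$, the Mean Value Theorem shows that it meets $S_{\alpha+e_i}$, and so it lies in $S_{\alpha+e_i}$.

Thus, with probability at least $1/2$, $f$ is smooth on $B(x,r)$ and satisfies $|\partial^\alpha f|\le\delta^{-1/k}\rho$ there for all $|\alpha|\le k$. By diagonalization, there are a radius $r\approx1$ and an event of probability at least $1/2$ on which these bounds hold for every fixed $k$. Refine to this event and localize to a ball $B$ of radius $r/3$. Then $2B\subset B(x,r)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{darboux}]
Refine so that each principal minor of the matrix of $\omega$ at $w$ is either small or $\approx1$. Choose a largest principal minor of the second kind, the empty minor being $1$. Its size is an even number $2s$. Call the corresponding coordinates $u$ and the others $v$. After localizing, the block $\omega_{uu}$ has a tame inverse. There are then tame vector fields
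\[ V_i=\partial_{v^i}+\sum_l\beta_i^l\,\partial_{u^l}\quad\text{with}\quad\omega(V_i,\partial_{u^l})=0\text{ for all }l. \]
For $i\ne i'$, the principal minor indexed by $(u,v^i,v^{i'})$ equals $\omega(V_i,V_{i'})^2\det\omega_{uu}$. It is small at $w$, by maximality. Hence the $1$-forms $\omega(V_i,\cdot)$ are small at $w$. By Proposition \ref{smooth}, they are small with all their derivatives on a ball, after refinement.

Localize once more, translate the center of the ball to the origin, and define
\[ F_t(u,v):=\exp\Big(t\sum_iv^iV_i\Big)(u,0),\qquad0\le t\le1. \]
These maps are tame uniformly in $t$. The Jacobian of $F_1$ is $1$ at the origin, so $F_1$ has a tame inverse on the double of the ball if the radius was chosen small enough. Since $\omega$ is closed, Cartan's homotopy formula gives
\[ F_1^*\omega-F_0^*\omega=d\int_0^1\sum_iv^i\,F_t^*\big(\omega(V_i,\cdot)\big)\,dt, \]
which is small. The form $F_0^*\omega$ is the pullback, by $(u,v)\mapsto u$, of the form $\bar\omega$ with matrix $\omega_{uu}(u,0)$. The proposition follows by taking $\alpha$ to be the $u$-component of $F_1^{-1}$.
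\end{proof}

\end{document}
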